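\documentclass{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{ques}[equation]{Question}
\theoremstyle{definition}
\newtheorem{ex}[equation]{Example}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{setup}[equation]{Setup}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Db}{\operatorname{D}^{\operatorname{b}}}
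\newcommand{\Ku}{\operatorname{Ku}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\HH}{\operatorname{HH}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Knum}{K_{\operatorname{num}}}
\newcommand{\ce}{\coloneqq}

\title{Exceptional objects on intersections of three quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Kuznetsov component of a general intersection of three quadrics is decomposable in every odd dimension $n \ge 5$ with $n \not\equiv 3 \pmod 8$. In dimension five, we construct an exceptional collection of maximal length, whose orthogonal is nonzero but numerically trivial.
\end{abstract}
\maketitle

\section{Introduction}

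Let $X \subseteq \PP^m$ be a smooth complex Fano complete intersection of type $(d_1, \dots, d_c)$, with all $d_i \ge 2$, and let $\iota \ce m + 1 - \sum d_i$ be its index. The \emph{Kuznetsov component}, or \emph{residual category}, of $X$ is defined by the semiorthogonal decomposition
\begin{equation}
\label{eqn:ku}
\Db(X) = \langle \Ku(X), \OO_X, \dots, \OO_X(\iota - 1) \rangle.
\end{equation}
A triangulated category is \emph{indecomposable} if it has no nontrivial semiorthogonal decomposition. The decomposition~\eqref{eqn:ku} can be refined for quadrics and intersections of two quadrics of even dimension~\cite{K08}. It can also be refined for certain complete intersections of type $(2,d)$, by restricting a spinor bundle from the quadric~\cite[Section 1.4]{KP}. It is a basic problem to decide whether there are any further refinements:

\begin{ques}
\label{question}
Suppose $\dim X \ge 3$, and $X$ is not of type $(2)$ or $(2,d)$. Is $\Ku(X)$ indecomposable?
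\end{ques}

The case of cubic threefolds is posed in the survey of Pertusi-Stellari~\cite{PS}; we do not know a reference for the question in the generality above. The answer is yes for hypersurfaces whose degree divides $m+1$, since $\Ku(X)$ is then a connected Calabi-Yau category~\cite{K19}. An argument of Kawatani-Okawa~\cite{KO} gives the same answer for general intersections of three quadrics of even dimension: see Remark~\ref{rem:even}. Quantum cohomology does not suggest a refinement either. In the conjectural dictionary between semiorthogonal decompositions and quantum spectra, $\Ku(X)$ corresponds to a single eigenvalue of multiplication by $c_1(X)$ \cite[Section 3]{KICM}.

\medskip
Our main result gives a negative answer to Question~\ref{question}, in infinitely many dimensions:

\begin{thm}
\label{introthm}
Let $n \ge 5$ be an odd integer with $n \not\equiv 3 \pmod 8$, and let $X \subseteq \PP^{n+3}$ be a general complete intersection of three quadrics.
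\begin{enumerate}
\item The category $\Ku(X)$ contains an exceptional object and is decomposable.
\item If $n = 5$, then there are exceptional objects $E_1, E_2, E_3$ and a semiorthogonal decomposition
$$
\Db(X) = \langle \cP, E_1, E_2, E_3, \OO_X, \OO_X(1), \OO_X(2) \rangle.
$$
The numerical Grothendieck group of $\cP$ is zero, and its Hochschild homology is $\CC^{27}[1] \oplus \CC^{27}[-1]$.
\end{enumerate}
\end{thm}

These collections are as long as possible: when $n \ge 7$, there is no exceptional pair in $\Ku(X)$ (Proposition~\ref{prop:sharp}). Our construction does not cover the dimensions $n \equiv 3 \pmod 8$, and it says nothing about Question~\ref{question} for hypersurfaces.

We deduce Theorem~\ref{introthm} from Theorem~\ref{transfer}, which produces exceptional collections in $\Ku(X)$ from cohomology vanishing on a del Pezzo surface of degree two. The starting point is Kuznetsov's description of $\Ku(X)$ in terms of a Clifford algebra on $\PP^2$ ramified along a curve of degree $n+4$~\cite{K08}. Up to Morita equivalence, we degenerate this algebra to a cyclic algebra ramified along the union of a quartic and a curve of degree $n$. Such cyclic algebras, and the induced modules we use, were studied by Chan~\cite{chan} and Chan-Kulkarni~\cite{CK}. For exceptional objects over Clifford algebras of conic bundles with discriminant of degree at most five, see Bernardara-Bolognesi~\cite{BB}. Our algebras behave instead like surfaces of general type with $p_g = 0$, where the strategy of deforming a collection from a special member was used by B\"ohning-Graf von Bothmer-Katzarkov-Sosna~\cite{BGKS}. From this point of view, Theorem~\ref{introthm}(2) is an analogue of the exceptional triples on fake projective planes of Galkin-Katzarkov-Mellit-Shinder~\cite{GKMS}.

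\subsection*{Conventions} We work over $\CC$, and ``general'' means ``in a dense Zariski open set''. Modules are left modules. An object $E$ is exceptional if $\Ext^*(E,E) = \CC$, and a sequence $E_1, \dots, E_s$ of such objects is an exceptional collection if $\Ext^*(E_i, E_j) = 0$ for $i > j$. A sheaf is \emph{acyclic} if all of its cohomology groups vanish. We write $\Knum$ for the quotient of the Grothendieck group by the kernel of the Euler form $\chi$. We identify line bundles with divisor classes.

\begin{setup}
\label{setup}
Fix an integer $k \ge 2$, and set $n \ce 2k+1$, $N \ce n+4$, and $\omega \ce \OO_{\PP^2}(-3)$. Let $Y$ be a del Pezzo surface of degree two and $H \ce -K_Y$. The system $|H|$ defines a double cover $\pi \colon Y \to \PP^2$ branched along a smooth quartic $B$. We let $\sigma$ denote the covering involution, so that
\begin{equation}
\label{eqn:sigma}
\sigma^*D = (D \cdot H)H - D
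\end{equation}
for every divisor class $D$. We also fix a presentation $\beta \colon Y \to \PP^2$ of $Y$ as a blowup at seven points, with exceptional curves $e_1, \dots, e_7$, and we set $\ell \ce \beta^*\OO(1)$. Thus $H = 3\ell - e_1 - \cdots - e_7$.
\end{setup}

\section{Background}

A \emph{quadratic bundle} will mean a vector bundle $V$ on $\PP^2$ with an injective symmetric map $q \colon V \to V^\vee \otimes \omega$. Its \emph{discriminant} is the curve $\Delta(q) \ce \{\det q = 0\}$, and we set $\theta(q) \ce \coker(q)$. Its \emph{even Clifford algebra} $\Cl_0(q)$ is a sheaf of $\OO_{\PP^2}$-algebras with underlying bundle $\bigoplus_{i \ge 0} (\bigwedge^{2i} V)(3i)$ \cite[Section 3]{K08}.

\subsection{Clifford algebras and theta characteristics}

Three quadrics in $N$ variables determine a symmetric $N \times N$ matrix of linear forms on $\PP^2$. If they cut out a smooth complete intersection $X \subseteq \PP^{n+3}$, we obtain a quadratic bundle $q_X \colon \OO(-2)^N \to \OO(-1)^N$.

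\begin{thm}[\cite{K08} Theorem 5.5]
\label{thm:hpd}
There is an equivalence $\Ku(X) \simeq \Db(\PP^2, \Cl_0(q_X))$.
\end{thm}

Since $n$ is odd, the even rational cohomology of $X$ is spanned by powers of the hyperplane class. The index of $X$ is $n-2$, and so
\begin{equation}
\label{eqn:rank}
\rank \Knum(\Ku(X)) = (n+1) - (n-2) = 3.
\end{equation}

Suppose $(V,q)$ is a quadratic bundle whose discriminant $\Delta$ is smooth. Then $q$ has corank one along $\Delta$, and $\theta = \theta(q)$ is a line bundle on $\Delta$. Dualizing $q$ gives $\theta \cong \mathcal{E}xt^1(\theta, \omega) \cong \theta^{-1} \otimes \omega_\Delta$, so $\theta$ is a theta characteristic. Let $\cS$ be the space of pairs $(\Delta, \theta)$ consisting of a smooth plane curve of degree $N$ and a theta characteristic on it. It is a finite \'etale cover of an open subset of $|\OO_{\PP^2}(N)|$.

\begin{thm}[\cite{B86} Proposition 3]
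\label{thm:components}
The space $\cS$ has three irreducible components. One consists of the pairs $(\Delta, \OO_\Delta(k+1))$. The other two, $\cS^+$ and $\cS^-$, consist of the remaining pairs with $h^0(\theta)$ even and odd, respectively.
\end{thm}

We have $h^0(\theta(q_X)) = 0$, and a general plane curve is the determinant of a symmetric matrix of linear forms by Dixon's Theorem~\cite{dixon}. It follows that
\begin{equation}
\label{eqn:nets}
X \mapsto (\Delta(q_X), \theta(q_X)) \text{ is a dominant rational map from the space of triples of quadrics to } \cS^+.
\end{equation}

\begin{thm}[\cite{K21} Proposition 1.1(3), Theorem 1.3, and Remark 1.4]
\label{thm:morita}
If two quadratic bundles determine the same point of $\cS^+$, then their even Clifford algebras are Morita equivalent.
\end{thm}

The two additional conditions in \cite[Theorem 1.3]{K21} are vacuous here, because the base is $\PP^2$ and $\omega$ has odd degree. To identify the component of $\cS$ in which a quadratic bundle lies, we use a standard semi-characteristic argument (cf.~\cite{kempf}):

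\begin{lem}
\label{lem:parity}
For any quadratic bundle $(V,q)$, we have $h^0(\theta(q)) \equiv \chi(V) \pmod 2$.
\end{lem}

\begin{proof}
By Serre duality, $q$ induces a map $b \colon H^1(V) \to H^1(V)^*$, and
$
h^0(\theta(q)) = h^2(V) - h^0(V) + h^1(V) - \rank(b).
$
Since $q$ is symmetric and classes of degree one anticommute, $b$ is skew-symmetric. Its rank is therefore even.
\end{proof}

\subsection{Deformations of quadratic bundles}

Quadratic bundles form an algebraic stack, locally of finite type over $\CC$. The deformations of $(V,q)$ are governed by the complex
$$
\cK(q) \ce \left[ \mathcal{E}nd(V) \to \Sym^2(V^\vee) \otimes \omega \right], \qquad A \mapsto qA + A^tq,
$$
in degrees $0$ and $1$: first order deformations are classified by $\bH^1(\cK(q))$, and obstructions lie in $\bH^2(\cK(q))$. Writing $\cH^0(q)$ and $\cH^1(q)$ for the cohomology sheaves of $\cK(q)$, we have an exact sequence
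\begin{equation}
\label{eqn:les}
\bH^1(\cK(q)) \to H^0(\cH^1(q)) \to H^2(\cH^0(q)) \to \bH^2(\cK(q)) \to H^1(\cH^1(q)).
\end{equation}
The first map sends a deformation to the class of the derivative of the matrix of $q$, computed in any local trivialization of the deformed bundle.

\begin{lem}
\label{lem:sheaves}
Let $(V,q)$ be a quadratic bundle.
\begin{enumerate}
\item If $q$ has corank at most one outside a finite set, then $\cH^0(q) \cong (\bigwedge^2 V)(3)$.
\item If $\Delta = \Delta(q)$ is smooth of degree $d$, then the derivative of the determinant induces an isomorphism $\cH^1(q) \cong \OO_\Delta(d)$.
\end{enumerate}
\end{lem}

\begin{proof}
Near a point of corank at most one, we may write $q = \diag(u_1, \dots, u_r)$, where $u_2, \dots, u_r$ are units. The $(i,j)$ entry of $qA + A^tq$ is $u_iA_{ij} + u_jA_{ji}$. Thus $qA + A^tq = 0$ if and only if $A = Sq$ for a skew-symmetric matrix $S$, which is unique. The map $(\bigwedge^2 V)(3) \to \cH^0(q)$ given by $S \mapsto Sq$ is therefore an isomorphism outside a finite set. Both sheaves are reflexive, and (1) follows. In the same coordinates, the $(1,1)$ entry identifies $\cH^1(q)$ with $\OO/(u_1)$. The derivative of the determinant sends a symmetric matrix $\delta$ to $u_2 \cdots u_r\delta_{11}$ modulo $u_1$, which gives (2).
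\end{proof}

\section{Proof of Theorem~\ref{introthm}}

Let $L$ be a line bundle on $Y$ with $L \cdot H = -n$. The norm $v \mapsto v \cdot \sigma^*v$ is a quadratic form on $\pi_*L$ with values in $\OO_{\PP^2}(-n)$. Twisting it gives a quadratic bundle $(V', q')$ with $V' \ce (\pi_*L)(k-1)$. If $Y$ has local equation $w^2 = a$, then $q'$ has local matrix $\diag(1,-a)$, so its discriminant is $B$. Choose a form $g$ of degree $n$ defining a smooth curve $C$ transverse to $B$. It determines a quadratic bundle $(V'', q'')$ with $V'' \ce \OO(-k-2)$. Let
$$
(V_0, q_0) \ce (V', q') \oplus (V'', q'')
$$
be the orthogonal sum. We have:
\begin{equation}
\label{eqn:special}
\Delta(q_0) = B \cup C, \qquad \theta(q_0) = \theta(q') \oplus \OO_C(k-1), \qquad \textstyle(\bigwedge^2V_0)(3) \cong \OO(-2) \oplus \pi_*L.
\end{equation}
By Riemann-Roch, $\chi(L + jH) = \chi(L) - jn + j(j+1)$, and $\chi(\OO_{\PP^2}(-k-2)) = \binom{k+1}{2}$. Hence
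\begin{equation}
\label{eqn:chi}
\chi(V_0) = \chi(L) + 1 - \binom{k}{2}.
\end{equation}

We first construct modules over $\cA_0 \ce \Cl_0(q_0)$, by induction from $Y$ as in \cite{CK}.

\begin{lem}
\label{lem:induce}
For each vector bundle $F$ on $Y$, there is a coherent, locally projective $\cA_0$-module $M(F)$, and
$$
\Ext^*_{\cA_0}(M(F), M(F')) \cong \Ext^*_Y(F, F') \oplus \Ext^*_Y(F, L \otimes \sigma^*F')
$$
for any two vector bundles $F$ and $F'$.
\end{lem}

\begin{proof}
We have $\cA_0 = \cB \oplus (V' \otimes V'')(3)$, where $\cB \ce \Cl_0(q')$. The rule $uv \mapsto u \cdot \sigma^*v$ identifies $\cB$ with $\pi_*\OO_Y$, and the second summand is $\pi_*L$. To find its bimodule structure, work locally with a generator $v_1$ of $L$ and $v_2 \ce wv_1$, so that $v_1^2 = 1$, $v_2^2 = -a$, and $v_1v_2 = -v_2v_1$. The function $w$ corresponds to $z \ce v_2v_1$. This element commutes with $V''$, and
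$$
zv_1 = v_2 = -v_1z, \qquad zv_2 = av_1 = -v_2z.
$$
So $\cB$ acts on $\pi_*L$ in the usual way on the left, and through $\sigma$ on the right. In particular, $\cA_0$ is a flat right $\cB$-module.

Set $M(F) \ce \cA_0 \otimes_\cB \pi_*F$. This is locally projective over $\cA_0$, because $\pi_*F$ is locally projective over $\cB$. As a $\cB$-module, $M(F')$ is $\pi_*(F' \oplus (L \otimes \sigma^*F'))$. The formula now follows from the adjunction between induction and restriction, both of which are exact.
\end{proof}

Next, we smooth the discriminant.

\begin{prop}
\label{prop:smooth}
Assume $H^2(Y, L) = 0$ and $\chi(V_0)$ is even. There exist a smooth irreducible variety $T$, a family $(V_t, q_t)_{t \in T}$ of quadratic bundles specializing to $(V_0, q_0)$ at a point $0 \in T$, and a dense open set $T^\circ \subseteq T$ such that $t \mapsto (\Delta(q_t), \theta(q_t))$ defines a dominant morphism $T^\circ \to \cS^+$.
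\end{prop}

\begin{proof}
By Lemma~\ref{lem:sheaves}(1) and~\eqref{eqn:special}, we have $H^2(\cH^0(q_0)) = 0$. The complex $\cK(q_0)$ is the direct sum of $\cK(q')$, $\cK(q'')$, and a complex of off-diagonal terms, whose differential is surjective wherever one of $q'$, $q''$ is nondegenerate. By Lemma~\ref{lem:sheaves}(2), the sheaf $\cH^1(q_0)$ is thus the sum of $\OO_B(4)$, $\OO_C(n)$, and a sheaf supported on $B \cap C$. So $H^1(\cH^1(q_0)) = 0$, and~\eqref{eqn:les} gives $\bH^2(\cK(q_0)) = 0$.

The stack of quadratic bundles is therefore smooth at $q_0$. A smooth chart provides a family over a smooth irreducible pointed variety $(T,0)$ whose Kodaira-Spencer map is surjective at every point. Shrinking $T$, we may assume $H^2((\bigwedge^2V_t)(3)) = 0$ for all $t$. By~\eqref{eqn:les} and Lemma~\ref{lem:sheaves}(1), the map
\begin{equation}
\label{eqn:ks}
\mathrm{T}_tT \to H^0(\cH^1(q_t))
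\end{equation}
is surjective when $t = 0$, and also whenever $\Delta(q_t)$ is smooth.

We claim that $\Delta(q_t)$ is smooth for general $t$. Let $\cD \subseteq \PP^2 \times T$ be the total discriminant; it is smooth along the smooth locus of $\Delta(q_0)$. Let $p \in B \cap C$. Near $p$, we have $q_0 = \diag(x,y,1)$, where $x$ and $y$ are local equations of $B$ and $C$. Thus
$$
\cH^1(q_0)_p = \OO_p/(x) \oplus \OO_p/(y) \oplus \OO_p/(x,y),
$$
where the last summand records the $(1,2)$ entry. Splitting off a unit, we may write the family near $(p,0)$ as the orthogonal sum of a nondegenerate form of rank one and a form
$
\left(\begin{smallmatrix} b_{11} & b_{12} \\ b_{12} & b_{22} \end{smallmatrix}\right)
$
that restricts to $\diag(x,y)$ at $t = 0$. A generator of the summand $\OO_p/(x,y)$ extends by zero to a global section of $\cH^1(q_0)$. Since~\eqref{eqn:ks} is surjective, $b_{12}$ has a nonzero derivative at $(p,0)$ in some direction along $T$. Hence $(b_{11}, b_{12}, b_{22})$ is a submersion to $\CC^3$ at $(p,0)$. Near this point, the singular locus of $\cD = \{b_{11}b_{22} = b_{12}^2\}$ therefore has codimension three in $\PP^2 \times T$. As $\cD \to T$ is proper, we may shrink $T$ so that the whole singular locus of $\cD$ has dimension less than $\dim T$. The claim now follows from generic smoothness.

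Let $T^\circ$ be the open set over which the discriminant is smooth. For $t \in T^\circ$, Lemma~\ref{lem:sheaves}(2) identifies~\eqref{eqn:ks} with the differential of the discriminant map $T^\circ \to |\OO_{\PP^2}(N)|$. This map is thus dominant, and so $T^\circ$ dominates one of the three components in Theorem~\ref{thm:components}.

It remains to determine which one. The sheaves $\theta(q_t)$ form a flat family over $T$, since each $q_t$ is injective. The line bundle $\theta(q')$ has degree two on the quartic $B$, so~\eqref{eqn:special} implies $H^0(\theta(q_0)(-k-1)) = 0$. By semicontinuity, $\theta(q_t) \not\cong \OO_{\Delta(q_t)}(k+1)$ for general $t$. Finally, $h^0(\theta(q_t))$ is even by Lemma~\ref{lem:parity}, because $\chi(V_t) = \chi(V_0)$. The component is therefore $\cS^+$.
\end{proof}

\begin{thm}
\label{transfer}
Let $L$ be a line bundle and $F_1, \dots, F_s$ an exceptional collection of vector bundles on $Y$. Assume:
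\begin{enumerate}
\item $L \cdot H = -n$, and $H^2(Y,L) = 0$;
\item $\chi(L) + 1 \equiv \binom{k}{2} \pmod 2$;
\item $F_i^\vee \otimes L \otimes \sigma^*F_j$ is acyclic for all $i \ge j$.
\end{enumerate}
Then $\Ku(X)$ contains an exceptional collection of length $s$, for a general intersection $X$ of three quadrics in $\PP^{n+3}$.
\end{thm}

\begin{proof}
By (1), (2), and~\eqref{eqn:chi}, Proposition~\ref{prop:smooth} applies. Let $\cA$ be the even Clifford algebra of the resulting family on $\PP^2 \times T$, with fibers $\cA_t = \Cl_0(q_t)$. By (3) and Lemma~\ref{lem:induce}, the modules $M_i \ce M(F_i)$ form an exceptional collection in $\Db(\PP^2, \cA_0)$.

Locally, $M_i$ is the image of an idempotent matrix over $\cA_0$. Idempotents lift along nilpotent thickenings, uniquely up to conjugation. The obstructions to lifting $M_i$ to a locally projective module over the successive infinitesimal neighborhoods of $0 \in T$ therefore lie in direct sums of copies of
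$$
H^2(\PP^2, \mathcal{E}nd_{\cA_0}(M_i)) = \Ext^2_{\cA_0}(M_i, M_i) = 0.
$$
By Grothendieck's Existence Theorem and Artin approximation, each $M_i$ extends to a coherent, locally projective $\cA$-module $\mathcal{M}_i$ after replacing $T$ with a connected \'etale neighborhood of $0$. This replacement preserves the conclusion of Proposition~\ref{prop:smooth}. The sheaves $\mathcal{H}om_\cA(\mathcal{M}_i, \mathcal{M}_j)$ are vector bundles on $\PP^2 \times T$, and their cohomology on the fiber over $t$ is $\Ext^*_{\cA_t}(\mathcal{M}_{i,t}, \mathcal{M}_{j,t})$. By semicontinuity, we may shrink $T$ so that $\mathcal{M}_{1,t}, \dots, \mathcal{M}_{s,t}$ is an exceptional collection for all $t$.

The image of $T^\circ$ contains a dense open subset of $\cS^+$. By~\eqref{eqn:nets}, for general $X$ there is a point $t \in T^\circ$ such that $q_t$ and $q_X$ determine the same point of $\cS^+$. Theorems~\ref{thm:hpd} and~\ref{thm:morita} now give $\Ku(X) \simeq \Db(\PP^2, \cA_t)$.
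\end{proof}

We verify condition (3) by restricting to conics. By a \emph{conic class}, we mean one of the classes $\ell - e_i$ or $f_{abcd} \ce 2\ell - e_a - e_b - e_c - e_d$, with $a,b,c,d$ distinct. A conic class $f$ satisfies $f^2 = 0$ and $f \cdot H = 2$, and it is the fiber class of a morphism $\varphi \colon Y \to \PP^1$ whose general fiber is a smooth rational curve.

\begin{lem}
\label{lem:acyclic}
Let $f$ be a conic class and $G$ a vector bundle on $Y$ with $\chi(G) = 0$. If the restriction of $G$ to a general member of $|f|$ is acyclic, then $G$ is acyclic. In particular, $\OO_Y(-D)$ is acyclic whenever $D^2 = D \cdot H - 2$ and $D \cdot f = 1$.
\end{lem}

\begin{proof}
The sheaf $\varphi_*G$ is torsion-free of rank zero, so it vanishes, and $R^1\varphi_*G$ has finite support. Thus $G$ has cohomology only in degree one, and $h^1(G) = -\chi(G) = 0$. For the last statement, note that $\chi(\OO_Y(-D)) = 1 + \frac{1}{2}(D^2 - D \cdot H)$.
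\end{proof}

\begin{proof}[Proof of Theorem~\ref{introthm}]
An exceptional object generates an admissible subcategory, which is a proper subcategory of $\Ku(X)$ by~\eqref{eqn:rank}. For Part (1), it therefore suffices to apply Theorem~\ref{transfer} with $s = 1$. The assumption $n \not\equiv 3 \pmod 8$ means $k \not\equiv 1 \pmod 4$. Set $f \ce f_{1234}$.

Suppose first that $k \equiv 2$ or $3 \pmod 4$, so that $\binom{k}{2}$ is odd. The class $D \ce e_1 + kf$ satisfies $D \cdot H = 2k+1$, $D^2 = 2k-1$, and $D \cdot f = 1$. By Lemma~\ref{lem:acyclic}, the line bundle $L \ce -D$ is acyclic. Theorem~\ref{transfer} thus applies with $F_1 = \OO_Y$.

Suppose next that $k \equiv 0 \pmod 4$, and set
$$
L \ce H - \ell - kf, \qquad F \ce \beta^*(\Omega_{\PP^2}(1)), \qquad G \ce F^\vee \otimes L \otimes \sigma^*F.
$$
The bundle $F$ is exceptional, since $\beta^*$ is fully faithful. We have $L \cdot H = -n$, $L \cdot f = 0$, and $L^2 = -3$. As $f$ is nef and $(K_Y - L) \cdot f = -2$, Serre duality gives $H^2(Y,L) = 0$. Also, $\chi(L) = -1-k$, so $\chi(L) + 1$ and $\binom{k}{2}$ are both even. We must show that $G$ is acyclic. Writing $[p]$ for the class of a point, we have $\ch(F) = \exp(-\ell/2)(2 - \frac{3}{4}[p])$. By~\eqref{eqn:sigma},
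$$
\ch(G) = \exp(\nu)(4 - 3[p]), \quad \text{where} \quad \nu = \tfrac{1}{2}(\ell - \sigma^*\ell) + L = -\tfrac{1}{2}H - kf.
$$
Since $\nu \cdot (\nu + H) = -\frac{1}{2}$, Riemann-Roch gives $\chi(G) = 4(1 - \frac{1}{4}) - 3 = 0$.

Let $\Gamma$ be a general member of $|f|$. The curve $\beta(\Gamma)$ is a smooth conic. The smooth curve $\sigma(\Gamma)$ has class $4\ell - (e_1 + \cdots + e_4) - 2(e_5 + e_6 + e_7)$, so its image under $\beta$ is a rational quartic with no point of multiplicity three. We recall how to split $\Omega_{\PP^2}(1)$ on such curves, following~\cite{ascenzi}. Let $\gamma \colon \PP^1 \to \PP^2$ be birational onto a curve of degree $d \ge 2$. By the Euler sequence, $\gamma^*(\Omega_{\PP^2}(1)) \cong \OO(-i) \oplus \OO(-j)$ with $1 \le i \le j$ and $i + j = d$. If $i = 1$, then there is a relation $y_0\gamma^*\lambda_0 + y_1\gamma^*\lambda_1 = 0$, where $y_0, y_1$ are coordinates on $\PP^1$, and $\lambda_0, \lambda_1$ are linear forms on $\PP^2$, not both zero. These forms are independent, as the curve is not a line. The forms $\gamma^*\lambda_0$ and $\gamma^*\lambda_1$ then have a common factor of degree $d-1$, so the curve has a point of multiplicity $d-1$. We conclude that
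$$
F|_\Gamma \cong \OO_{\PP^1}(-1)^2 \quad \text{and} \quad (\sigma^*F)|_\Gamma \cong \OO_{\PP^1}(-2)^2.
$$
Thus $G|_\Gamma \cong \OO_{\PP^1}(-1)^4$, and $G$ is acyclic by Lemma~\ref{lem:acyclic}. Theorem~\ref{transfer} applies with $F_1 = F$, which completes the proof of Part (1).

For Part (2), we have $k = 2$. Write
$
[d;x,y,z] \ce d\ell - x(e_1 + e_2 + e_3) - y(e_4 + e_5 + e_6) - ze_7,
$
and consider the line bundles
$$
F_1 \ce [6;3,2,1], \qquad F_2 \ce [5;2,2,2], \qquad F_3 \ce 0, \qquad L \ce -[4;0,2,1].
$$
We claim that $\OO_Y(-D)$ is acyclic for each of the nine classes $D$ in the table below. This property is preserved by $D \mapsto \sigma^*D$ and, by Serre duality, by $D \mapsto H - D$. The middle column gives a class $D'$ obtained from $D$ by these operations. In each row, $(D')^2 = D' \cdot H - 2$, and $D'$ has intersection number one with the conic class in the last column. The claim therefore follows from Lemma~\ref{lem:acyclic}.
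$$
\renewcommand{\arraystretch}{1.2}
\begin{array}{r@{\;=\;}l|r@{\;=\;}l|c}
\multicolumn{2}{c|}{D} & \multicolumn{2}{c|}{D'} & \text{conic class} \\ \hline
F_2 - F_1 & [-1;-1,0,1] & H - D & [4;2,1,0] & f_{1234} \\
F_3 - F_1 & -[6;3,2,1] & \sigma^*(H - D) & [3;0,1,2] & \ell - e_7 \\
F_3 - F_2 & -[5;2,2,2] & \sigma^*(H - D) & [1;0,0,0] & \ell - e_7 \\ \hline
F_1 - \sigma^*F_1 - L & [10;4,4,1] & \sigma^*D & [5;1,1,4] & \ell - e_7 \\
F_2 - \sigma^*F_1 - L & [9;3,4,2] & \sigma^*D & [3;1,0,2] & \ell - e_7 \\
F_3 - \sigma^*F_1 - L & [4;1,2,0] & D & [4;1,2,0] & f_{1456} \\
F_2 - \sigma^*F_2 - L & [11;3,5,4] & \sigma^*D & [4;2,0,1] & f_{1237} \\
F_3 - \sigma^*F_2 - L & [6;1,3,2] & D & [6;1,3,2] & f_{4567} \\
F_3 - \sigma^*F_3 - L & [4;0,2,1] & D & [4;0,2,1] & f_{4567}
\end{array}
$$
The first three rows show that $F_1, F_2, F_3$ is an exceptional collection, and the last six give condition (3) of Theorem~\ref{transfer}. The last row says that $L$ is acyclic; since $L \cdot H = -5$ and $\binom{2}{2} = 1$, conditions (1) and (2) hold as well. We obtain an exceptional collection $E_1, E_2, E_3$ in $\Ku(X)$. Let $\cP$ be its right orthogonal in $\Ku(X)$.

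The group $\Knum(\cP)$ is torsion-free, and it has rank zero by~\eqref{eqn:rank}, so it vanishes. By \cite[Chapter VI]{B77}, the Hodge structure on $H^5(X)$ has level one, and the intermediate Jacobian of $X$ is the Prym variety of an \'etale double cover of $\Delta(q_X)$, a curve of genus $28$. Thus $h^{3,2}(X) = 27$, and the Hochschild-Kostant-Rosenberg Theorem gives $\HH_*(X) = \CC^{27}[1] \oplus \CC^6 \oplus \CC^{27}[-1]$. Hochschild homology is additive for semiorthogonal decompositions~\cite{K09}, and each of the six exceptional objects contributes $\CC$ in degree zero. The formula for $\HH_*(\cP)$ follows.
\end{proof}

\begin{rem}
Let $R$ be the homogeneous coordinate ring of a variety $X$ as in Theorem~\ref{introthm}. By \cite[Theorem 2.5]{orlov}, $\Ku(X)$ is equivalent to the graded singularity category of $R$. So there is a nonfree graded maximal Cohen-Macaulay $R$-module $M$ such that $\Ext^i_R(M,M)$ vanishes in internal degree zero for every $i > 0$.
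\end{rem}

\section{Examples}

We begin by showing that Theorem~\ref{introthm}(1) cannot be improved when $n \ge 7$. As for exceptional bundles on $\PP^2$~\cite{rudakov}, the constraint is an equation of Markov type.

\begin{prop}
\label{prop:sharp}
If $X$ is as in Theorem~\ref{introthm} and $n \ge 7$, then $\Ku(X)$ contains no exceptional pair.
\end{prop}

\begin{proof}
By the proof of Theorem~\ref{transfer}, we have $\Ku(X) \simeq \Db(\PP^2, \cA)$, where $\cA$ is the even Clifford algebra of a quadratic bundle of rank three that determines a point $(\Delta, \theta) \in \cS^+$. The components of its singular conics form the double cover of $\Delta$ associated to the nontrivial $2$-torsion line bundle $\theta(-k-1)$. So $\cA$ is generically a quaternion division algebra~\cite{AM}, and the rank over $\OO_{\PP^2}$ of any coherent $\cA$-module is divisible by four.

Set $\iota \ce n-2$. The bundle $\cA$ has rank $4$ and degree $-N$, so $\chi(\cA(j)) = 2j^2 - \iota j + \chi(\cA)$. The Euler form thus has rank three on the span of the classes $[\cA(j)]$, and by~\eqref{eqn:rank} these classes span $\Knum(\Ku(X))_\Q$. Given an object $E$ of class $\sum a_j[\cA(j)]$, set $r \ce \sum a_j$, $c \ce 2\sum ja_j$, and $s \ce 2\sum j^2a_j$. As a complex of $\OO_{\PP^2}$-modules, $E$ has rank $4r$ and degree $2c - Nr$; hence $r$ and $2c$ are integers. For a second object $E'$ with invariants $r', c', s'$, we have
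$$
\chi(E,E') = \chi(\cA)rr' + rs' + r's - cc' - \tfrac{\iota}{2}z, \quad \text{where} \quad z \ce rc' - r'c.
$$
Both $2z$ and $\iota z = \chi(E',E) - \chi(E,E')$ are integers, and $\iota$ is odd, so $z \in \Z$. Expanding gives
$$
(r')^2\chi(E,E) + r^2\chi(E',E') - 2rr'\chi(E,E') = \iota rr'z - z^2.
$$
If $E', E$ is an exceptional pair, then $r^2 + (r')^2 + z^2 = \iota rr'z$. Moreover, $r \ne 0$, since otherwise $\chi(E,E) = -c^2 \le 0$. By a theorem of Hurwitz~\cite{hurwitz}, this equation has a nonzero integer solution only for $\iota = 1$ or $3$. But $\iota \ge 5$.
\end{proof}

In dimension five, one can also see an exceptional object without deforming.

\begin{ex}
Let $X \subseteq \PP^8$ be the intersection of a general three-dimensional space $\Lambda$ of quadrics. By \cite[Theorem 2.1]{DM}, the scheme of planes in $X$ is finite, reduced, and nonempty. Let $\PP(K)$ be such a plane and $W \ce \CC^9/K$. The quadrics induce a map $\tau \colon W \to K^* \otimes \Lambda^*$, and hence two maps between vector spaces of dimension $18$:
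$$
K^* \otimes W \to \Sym^2(K^*) \otimes \Lambda^* \quad \text{and} \quad \Lambda^* \otimes W \to K^* \otimes \Sym^2(\Lambda^*).
$$
The kernel of the first is the tangent space to the scheme of planes, so the first map is bijective. By the symmetry between $K$ and $\Lambda$, the second is bijective for a general tensor $\tau$. The variety of pairs consisting of a plane and three quadrics containing it is irreducible and generically finite over the space of triples of quadrics. So the second map is bijective for every plane in a general $X$.

Hyperbolic reduction of $q_X$ along $K$ \cite[Section 2.1]{K21} gives a quadratic bundle $(V,q)$ with the same cokernel as $q_X$ and an exact sequence
$$
0 \to V(3) \to W \otimes \OO(1) \to K^* \otimes \OO(2) \to 0.
$$
By the previous paragraph, $V(3)$ is acyclic, and so is its Serre dual $V^\vee(-6) \cong (\bigwedge^2V)(3)$. Thus $H^*(\Cl_0(q)) = \CC$. That is, the free module of rank one is an exceptional object of $\Db(\PP^2, \Cl_0(q)) \simeq \Ku(X)$.
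\end{ex}

\begin{rem}
\label{rem:even}
Theorem~\ref{introthm} has no analogue in even dimension. If $X$ is a general intersection of three quadrics of even dimension $2m \ge 4$, then $\Ku(X) \simeq \Db(S, \alpha)$, where $S$ is the double plane branched along the discriminant, and $\alpha$ is a Brauer class~\cite{K08}. The canonical bundle of $S$ is the pullback of $\OO_{\PP^2}(m-1)$, so it is globally generated. The argument of Kawatani-Okawa~\cite{KO}, which applies equally to twisted sheaves, then shows that $\Ku(X)$ is indecomposable.
\end{rem}

\end{document}
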